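\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\lin}{{\mathrm{lin}}\,}
\newcommand{\inte}{{\mathrm{int}}\,}
\newcommand{\dH}{\det\nolimits_H}
\newcommand{\Mean}{{\mathsf M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Monotone maps and shadows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among all Borel sets in $\R^n$ of a given volume, balls have the smallest mean $k$-dimensional shadow, for every $k$, and we determine the cases of equality. No convexity, connectedness, or regularity is assumed, and shadows are measured without multiplicity. The same holds for the geometric mean, which gives the sharp constant in the averaged Loomis--Whitney inequality, and for a range of negative means. For hyperplanes more is true: Every bounded Borel set of positive volume can be replaced by a zonoid of the same volume, none of whose shadows is larger. Petty's projection inequality therefore holds for arbitrary Borel sets.
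\end{abstract}

\maketitle

\section{Introduction}

One of the oldest ways to estimate the size of an object is to look at its shadows. Cauchy found that the surface area of a convex body is proportional to the mean volume of its orthogonal projections on hyperplanes, and Kubota's formula expresses the other intrinsic volumes through projections of lower dimension. The isoperimetric inequalities for intrinsic volumes can therefore be written as
\begin{equation}\label{mean}
\int_{\cG(n,k)}\cH^k(A|H)\,dH\ \ge\ \kappa_k\left(\frac{\cH^n(A)}{\kappa_n}\right)^{k/n}.
\end{equation}
Here $A$ is a convex body in $\R^n$, $A|H$ is its projection, or {\em shadow}, on the $k$-dimensional subspace $H$, and equality holds for balls. (See Section~\ref{Prelim} for notation and the books \cite{Gar, Sch} for background.)

Both sides of \eqref{mean} make sense for any Borel set, and one may ask whether the inequality survives. It does not follow from the isoperimetric inequality for general sets. Perimeter counts all the crossings of a line with the boundary, while a shadow records only that the line meets the set, so \eqref{mean} with $k=n-1$ is the stronger statement. Nor can one pass to the convex hull, which usually enlarges the shadows. The planar question was asked by Aubrun \cite{Au}. In any dimension, averaging the Loomis--Whitney inequality \cite{LW} over rotations gives \eqref{mean} with the smaller right-hand side $\cH^n(A)^{k/n}$. That inequality, like Ball's generalization of it \cite{Ba}, is sharp for cubes and not for balls.

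The question belongs to a larger one. For $p\in\R$, let
\begin{equation}\label{Q}
Q_{k,p}(A)=\left(\int_{\cG(n,k)}\left(\frac{\cH^k(A|H)}{\kappa_k}\right)^p dH\right)^{1/(kp)},
\end{equation}
with the geometric mean used when $p=0$, and let $r(A)$ be the radius of a ball with the same volume as $A$. The inequality
\begin{equation}\label{main}
Q_{k,p}(A)\ge r(A)
\end{equation}
is \eqref{mean} when $p=1$ and becomes stronger as $p$ decreases. For convex bodies and $p=-n$, it is the Blaschke--Santal\'o inequality (applied to the difference body) if $k=1$, and Petty's projection inequality \cite{Pe} if $k=n-1$. Lutwak \cite{Lu} conjectured the remaining cases, and these were proved by Milman and Yehudayoff \cite{MY}. They interpret the case $p=0$ as a sharp averaged Loomis--Whitney inequality and raise the problem of passing from convex bodies to general compact sets. Zhang \cite{Zh} had extended Petty's inequality to nonconvex domains, but with shadows counted with multiplicity. To our knowledge, \eqref{main} was not known for general compact sets for any $k\ge2$, even when $p=1$ and $n=3$.

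The proof in \cite{MY} uses Steiner symmetrization, which can greatly enlarge the mean shadow of a nonconvex set; see Example~\ref{exCantor}. Our argument has some parallels with the work of Bianchi, Gardner, Gronchi, and Kiderlen \cite{BGGK}. They discard the formula defining a symmetrization and keep only two properties, monotonicity and preservation of measure. These are then examined on families of parallel flats, where the first property supplies an inclusion and the second can turn it into an equality. They also show that such maps are compatible with composition by an increasing function of one variable, and that they become rigid when they respect cylinders.

We work with a different map, the monotone measure-preserving map of Brenier \cite{Br} and McCann \cite{Mc1}. Monotonicity now refers to a map between points, and it is inherited by the restriction to every flat, in every direction. The use of such maps in isoperimetry goes back to Gromov \cite{Gro1, Gro2}. We also borrow from Alesker, Dar, and Milman \cite{ADM} the device of parametrizing two sets over all of $\R^n$ and comparing the Jacobians by mixed discriminants, and from Barthe \cite{Bar} that of assembling a map from increasing functions of linear forms. The observation that removes convexity is Lemma~\ref{lemShadow}: On almost every flat, the pointwise Jacobian of the restricted map measures a subset of the true shadow, with no contribution from the gaps in the set.

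The first main result, Theorem~\ref{thmHalf}, proves \eqref{main} for $p=-n/2$, every $k$, and every Borel set of finite positive measure, together with its equality condition. This settles \eqref{mean} and the averaged Loomis--Whitney problem. In Section~\ref{Zonoids} we turn to averages that are not rotation invariant. Theorem~\ref{thmMink} extends Minkowski's inequality for mixed volumes with a zonoid to arbitrary sets. It leads to the second main result, Theorem~\ref{thmZonoid}, which replaces a set by a zonoid of equal volume whose shadow on each hyperplane is no larger. This is a counterpart, for all hyperplanes at once, of the box theorem of Bollob\'as and Thomason \cite{BT} on coordinate projections.

These results are combined in Theorem~\ref{thmAll}, which proves \eqref{main} for all $p\ge -n$ when $k=1$ or $n-1$, and for $p\ge-\max\{n/2,k+1\}$ otherwise. In particular, the problem from \cite{MY} is completely solved in $\R^2$ and $\R^3$. We do not know whether \eqref{main} holds for general sets when $2\le k\le n-2$ and $-n\le p<-\max\{n/2,k+1\}$. Section~\ref{Functions} gives a version for functions that implies Zhang's affine Sobolev inequality.

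\section{Preliminaries}\label{Prelim}

Throughout, $n\ge2$ and $k\in\{1,\dots,n-1\}$. We write $o$ for the origin, $B^n$ for the closed unit ball, $\kappa_n$ for its volume, and $\cH^k$ for $k$-dimensional Hausdorff measure. Integration over the Grassmannian $\cG(n,k)$ is with respect to the rotation-invariant probability measure. The orthogonal projections of a point $x$ and a set $A$ on a subspace $H$ are $x|H$ and $A|H$. Two sets in $\R^n$ are {\em essentially} equal if they differ by an $\cH^n$-null set. The $m$-dimensional volume of the parallelepiped spanned by $u_1,\dots,u_m$ is $[u_1,\dots,u_m]$.

Unless stated otherwise, $A$ is a Borel set in $\R^n$ with $0<\cH^n(A)<\infty$. We put
$$r(A)=\left(\cH^n(A)/\kappa_n\right)^{1/n}\quad{\text{and}}\quad s_A(H)=\cH^k(A|H)/\kappa_k\in(0,\infty]$$
for $H\in\cG(n,k)$. Since projections of Borel sets are analytic, $s_A$ is well defined and universally measurable. If $\Mean_p$ denotes the $p$th mean over $\cG(n,k)$, with $\infty^p=0$ for $p<0$, then $Q_{k,p}(A)=\Mean_p(s_A)^{1/k}$. Recall that $\Mean_p(s)\le\Mean_q(s)$ for $p<q$, and that equality with a finite positive value forces $s$ to be constant almost everywhere.

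If $M$ is a positive definite $n\times n$ matrix, then $\dH M$ is the determinant of the restriction of its quadratic form to $H$, computed in an orthonormal basis. For an invertible linear map $T$,
\begin{equation}\label{linear}
s_{TA}(H)=\left(\dH (TT^*)\right)^{1/2}s_A(T^*H).
\end{equation}
The next identity is well known; it is the case of ellipsoids in Grinberg's invariance theorem \cite{Gri}.

\begin{lem}\label{lemDet}
If $M$ is positive definite, then
$$\int_{\cG(n,k)}(\dH M)^{-n/2}\,dH=(\det M)^{-k/2}.$$
\end{lem}

\begin{proof}
By the linear Blaschke--Petkantschin formula \cite[Theorem~7.2.1]{SW}, the integral of $\exp(-\sum_{i=1}^k x_i\cdot Mx_i)$ over $(\R^n)^k$ is a constant multiple of
$$\int_{\cG(n,k)}\int_{H^k}e^{-\sum_i x_i\cdot Mx_i}\,[x_1,\dots,x_k]^{n-k}\,dx_1\cdots dx_k\,dH.$$
The former integral is proportional to $(\det M)^{-k/2}$. A linear substitution in $H$ shows that the inner integral in the latter is proportional to $(\dH M)^{-k/2-(n-k)/2}$. The constants depend only on $n$ and $k$, and are fixed by taking $M=I$.
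\end{proof}

A finite convex function $f$ has a second-order Taylor expansion at almost every point, by Aleksandrov's theorem. The symbol $D^2f$ always denotes the matrix in this expansion, and never the distributional Hessian. We need the following two results, valid in every dimension.

\smallskip

(a) (See \cite{Br} and \cite[Main Theorem]{Mc1}.) Given two absolutely continuous measures with the same finite positive mass, there is a convex function whose gradient pushes the first forward to the second. This gradient is unique almost everywhere with respect to the first measure.

(b) (See \cite[Theorem~4.4]{Mc2}.) If $f$ is convex and $\nabla f$ pushes $\rho\,dy$ forward to $\rho'\,dx$, where $\rho$ and $\rho'$ are integrable, then $\rho(y)=\rho'(\nabla f(y))\det D^2f(y)$ for almost all $y$ with $\rho(y)>0$.

\smallskip

Finally, if $K$ is an $o$-symmetric convex body, then
\begin{equation}\label{classical}
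Q_{1,-n}(K)\ge r(K)\quad{\text{and}}\quad Q_{n-1,-n}(K)\ge r(K),
\end{equation}
with equality in either if and only if $K$ is an ellipsoid. These are the Blaschke--Santal\'o and Petty projection inequalities; see \cite[Chapter~9]{Gar} or \cite[Chapter~10]{Sch}.

\section{Monotone measure-preserving maps}\label{Maps}

We begin with a standard form of the area formula.

\begin{lem}\label{lemArea}
Let $g:\R^k\to\R$ be convex and let $E$ be a measurable set at each point of which $D^2g$ exists and is positive definite. Then $\nabla g$ is injective on $E$ and
$$\cH^k(\nabla g(E))=\int_E\det D^2g(z)\,dz.$$
\end{lem}

\begin{proof}
If $\nabla g(z)=\nabla g(z')$ for distinct $z,z'\in E$, then $g$ is affine on the segment joining them, contradicting the positive definiteness of $D^2g(z)$. For $z\in E$ we have
$$\nabla g(z')=\nabla g(z)+D^2g(z)(z'-z)+o(\|z'-z\|)$$
as $z'\to z$ in $E$; see \cite[Theorem~14.25]{Vi}. Hence $E$ is a countable disjoint union of measurable sets on which $\nabla g$ is Lipschitz. The area formula for Lipschitz maps \cite[Section~3.3]{EG} applies on each of them, and their images are disjoint.
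\end{proof}

Let $\rho$ be a positive continuous function on $\R^n$ whose integral is $\cH^n(A)$. By (a), there is a convex function $f$ whose gradient pushes $\rho\,dy$ forward to Lebesgue measure on $A$. Since $\rho$ is positive, $f$ is finite almost everywhere, and hence everywhere. We call $\nabla f$ the {\em monotone map from $\rho$ to $A$}. By (b),
\begin{equation}\label{MA}
\nabla f(y)\in A\quad{\text{and}}\quad \det D^2f(y)=\rho(y)
\end{equation}
for almost all $y\in\R^n$. In particular, $D^2f$ is positive definite almost everywhere. The map $\nabla f$ may well be discontinuous, as it has to jump across the gaps in $A$.

\begin{lem}\label{lemShadow}
Let $\nabla f$ be the monotone map from $\rho$ to $A$ and let $H\in\cG(n,k)$. The following hold for almost all $y\in H^\perp$.

\noindent{\rm(i)} We have
\begin{equation}\label{shadow}
\int_H\dH D^2f(y+z)\,dz\le\cH^k(A|H).
\end{equation}

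\noindent{\rm(ii)} If the two sides of \eqref{shadow} are equal and finite, then $z\mapsto\nabla f(y+z)|H$ pushes the measure $\dH D^2f(y+z)\,dz$ on $H$ forward to Lebesgue measure on $A|H$.
\end{lem}

\begin{proof}
By Fubini's theorem, for almost all $y\in H^\perp$ there is a set $E\subset H$ of full measure such that \eqref{MA} holds at $y+z$ for each $z\in E$. The function $g(z)=f(y+z)$ is convex on $H$, and for $z\in E$,
$$\nabla g(z)=\nabla f(y+z)|H\in A|H\quad{\text{and}}\quad \det D^2g(z)=\dH D^2f(y+z)>0.$$
Thus $\nabla g(E)\subset A|H$, and (i) follows from Lemma~\ref{lemArea}. The same lemma, applied to subsets of $E$, shows that $\nabla g$ pushes $\det D^2g\,dz$ forward to Lebesgue measure on $\nabla g(E)$. Under the hypothesis of (ii), this subset of $A|H$ has the same finite measure as $A|H$, so the two sets differ by a null set.
\end{proof}

For the equality conditions we adapt a notion from \cite{BGGK} to maps between points. We say that $S:\inte B^n\to\R^n$ {\em respects $H$-cylinders} if there is a map $S_H$ such that $S(x)|H=S_H(x|H)$ for almost all $x$.

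\begin{lem}\label{lemRigid}
Let $S:\inte B^n\to\R^n$ be measurable and locally bounded. If $S$ respects $H$-cylinders for almost all $H\in\cG(n,k)$, then there are $\tau\in\R$ and $b\in\R^n$ such that $S(x)=\tau x+b$ for almost all $x$.
\end{lem}

\begin{proof}
Let $\eta$ be a smooth function with compact support in $\inte B^n$, and define a linear map $L$ by $Lu=\int S(x)\,\partial_u\eta(x)\,dx$. If $S$ respects $H$-cylinders, then Fubini's theorem gives $v\cdot Lu=0$ for $v\in H$ and $u\in H^\perp$. By continuity this holds for every $H\in\cG(n,k)$, and hence for every pair of orthogonal vectors $u,v$. Therefore $L$ is a multiple of the identity.

It follows that, as distributions, $\partial_jS_i=0$ for $i\ne j$, and $\partial_iS_i=\tau$ is independent of $i$. Given $j$, choose $i\neq j$. Then $\partial_j\tau=\partial_i\partial_jS_i=0$. Thus $\tau$ is constant and the result follows.
\end{proof}

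\section{Mean shadows}\label{Means}

We shall compare $A$ with the unit ball by means of the convex function
$$\Phi(y)=(1+\|y\|^2)^{1/2}.$$
Its gradient $\nabla\Phi(y)=y/\Phi(y)$ is a diffeomorphism from $\R^n$ onto $\inte B^n$, and
$$N(y):=D^2\Phi(y)=\frac1{\Phi(y)}\left(I-\frac{y\otimes y}{\Phi(y)^2}\right).$$
Consequently,
\begin{equation}\label{detN}
\det N(y)=\Phi(y)^{-n-2}\quad{\text{and}}\quad \dH N(y)=\Phi(y)^{-k-2}\,\Phi(y|H^\perp)^2
\end{equation}
for $H\in\cG(n,k)$. In particular, $\int_{\R^n}\Phi^{-n-2}\,dy=\kappa_n$. If $y\in H^\perp$ and $z\in H$, the substitution $z=\Phi(y)v$ gives $\Phi(y+z)=\Phi(y)\Phi(v)$, and hence
\begin{equation}\label{scale}
\dH N(y+z)\,dz=\Phi(v)^{-k-2}\,dv\quad{\text{and}}\quad \nabla\Phi(y+z)|H=v/\Phi(v).
\end{equation}
The measure in \eqref{scale} has total mass $\kappa_k$.

\begin{thm}\label{thmHalf}
If $A$ is a Borel set in $\R^n$ of finite positive measure and $1\le k\le n-1$, then
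$$Q_{k,-n/2}(A)\ge r(A).$$
Equality holds if and only if $A$ is essentially equal to a ball $B$ and $s_A=s_B$ almost everywhere on $\cG(n,k)$.
\end{thm}

\begin{proof}
We may assume that $r(A)=1$. Let $\nabla f$ be the monotone map from $\rho=\det N$ to $A$ and put $M=D^2f$, so that $\det M=\det N$ almost everywhere. For $H\in\cG(n,k)$, define a measure on $\R^n$ by
$$d\nu_H(y)=c\,\Phi(y|H^\perp)^{-n-2}\,\dH N(y)\,dy,$$
where $c=c(n,k)$ is determined by $c\int_{H^\perp}\Phi^{-n-2}=1/\kappa_k$. By \eqref{scale}, $\nu_H$ is a probability measure. Let $R_H=\dH M/\dH N$. Multiplying \eqref{shadow} by $c\,\Phi(y)^{-n-2}$ and integrating over $y\in H^\perp$, we obtain
\begin{equation}\label{step1}
\int_{\R^n}R_H\,d\nu_H\le s_A(H).
\end{equation}
Jensen's inequality and \eqref{detN} now yield
\begin{equation}\label{step2}
s_A(H)^{-n/2}\le\int_{\R^n}R_H^{-n/2}\,d\nu_H
=c\int_{\R^n}(\dH M(y))^{-n/2}\,\Phi(y)^{-(k+2)(n+2)/2}\,dy.
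\end{equation}
The powers of $\Phi(y|H^\perp)$ have canceled, so $H$ appears on the right only through $\dH M$. By Fubini's theorem and Lemma~\ref{lemDet},
\begin{equation}\label{step3}
\int_{\cG(n,k)}\int_{\R^n}R_H^{-n/2}\,d\nu_H\,dH=c\int_{\R^n}(\det M)^{-k/2}\,\Phi^{-(k+2)(n+2)/2}\,dy.
\end{equation}
The identity \eqref{step3} is valid for any measurable field $M$ of positive definite matrices. Its right-hand side is unchanged when our $M$ is replaced by $N$, and its left-hand side then becomes $1$. Thus both sides equal $1$, and \eqref{step2} gives $\int s_A^{-n/2}\,dH\le1$, as required.

Suppose that equality holds. Then for almost all $H$, equality holds in \eqref{step2}, with a finite positive value. Fix such an $H$ and put $\lambda=s_A(H)<\infty$. Equality in Jensen's inequality and in \eqref{step1} shows that $R_H=\lambda$ almost everywhere, and that equality holds in \eqref{shadow} for almost all $y\in H^\perp$. By Lemma~\ref{lemShadow}(ii) and \eqref{scale}, for almost all $y\in H^\perp$ the map
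\begin{equation}\label{Gy}
v\mapsto\nabla f(y+\Phi(y)v)|H,\qquad v\in H,
\end{equation}
pushes $\lambda\,\Phi(v)^{-k-2}\,dv$ forward to Lebesgue measure on $A|H$. It is the gradient of the convex function $v\mapsto f(y+\Phi(y)v)/\Phi(y)$. Neither of the two measures depends on $y$. By the uniqueness in (a), there is a single map $G_H$ that agrees with \eqref{Gy} for almost all $(y,v)$.

Let $S=\nabla f\circ(\nabla\Phi)^{-1}$. This map is defined almost everywhere on $\inte B^n$, is locally bounded, and pushes Lebesgue measure on $B^n$ forward to Lebesgue measure on $A$. If $x=\nabla\Phi(y+\Phi(y)v)$, then $x|H=v/\Phi(v)$ by \eqref{scale}, so $v$ is a function of $x|H$. Since $S(x)|H=G_H(v)$ for almost all $x$, the map $S$ respects $H$-cylinders. This is true for almost all $H$, so Lemma~\ref{lemRigid} gives $S(x)=\tau x+b$. Hence $A$ is essentially equal to a ball $B$ of radius $1$. By Fubini's theorem, $s_A\ge s_B=1$ everywhere, and the assumed equality forces $s_A=1$ almost everywhere. The converse is clear.
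\end{proof}

By the monotonicity of means, Theorem~\ref{thmHalf} implies \eqref{mean} for all Borel sets of finite positive measure, as well as the sharp averaged Loomis--Whitney inequality
$$\int_{\cG(n,k)}\log\cH^k(A|H)\,dH\ \ge\ \log\kappa_k+\frac kn\log\frac{\cH^n(A)}{\kappa_n}.$$
The equality condition for both is the one in the theorem.

\section{Zonoids}\label{Zonoids}

Let $\mu$ be a finite Borel measure on $S^{n-1}$ that is not concentrated on a hyperplane through $o$, and let $Z$ be the {\em zonoid} with support function $h_Z(x)=\int|x\cdot u|\,d\mu(u)$. It is a {\em zonotope} if $\mu$ has finite support. With $m=n-k$, define
\begin{equation}\label{Vk}
V_k(A,Z)=\frac{2^mk!}{n!}\int\cH^k\big(A|\{u_1,\dots,u_m\}^\perp\big)\,[u_1,\dots,u_m]\,d\mu^m,
\end{equation}
where the integral is over linearly independent $m$-tuples. When $A$ is a convex body, this is the mixed volume of $k$ copies of $A$ and $m$ copies of $Z$. In particular,
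\begin{equation}\label{volZ}
V_k(Z,Z)=\cH^n(Z)=\frac{2^n}{n!}\int[u_1,\dots,u_n]\,d\mu^n;
\end{equation}
see \cite[Section~5.3]{Sch}.

\begin{thm}\label{thmMink}
If $A$ is a Borel set of finite positive measure, then
$$V_k(A,Z)\ge\cH^n(A)^{k/n}\,\cH^n(Z)^{(n-k)/n}.$$
\end{thm}

\begin{proof}
By homogeneity, we may assume that $\cH^n(A)=\cH^n(Z)$. Let $\varphi(t)=\tanh t$; all that matters is that $\varphi'$ is positive, bounded, and continuous, with integral $2$. In this proof, let
$$N(y)=\int\varphi'(y\cdot u)\,u\otimes u\,d\mu(u).$$
This is a continuous field of positive definite matrices, the derivative of the map $y\mapsto\int\varphi(y\cdot u)\,u\,d\mu(u)$.

Let $1\le j\le n$, let $u_1,\dots,u_j$ be linearly independent, and put $H=\{u_1,\dots,u_j\}^\perp$. The substitution $t_i=y\cdot u_i$ gives
\begin{equation}\label{prod}
\int_{H^\perp}\prod_{i=1}^j\varphi'(y\cdot u_i)\,dy=\frac{2^j}{[u_1,\dots,u_j]}.
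\end{equation}
Writing a positive definite matrix $M$ in block form with respect to $H\oplus H^\perp$, we see that the coefficient of $t_1\cdots t_j$ in $\det(M+\sum_it_i\,u_i\otimes u_i)$ is $[u_1,\dots,u_j]^2\dH M$. (When $H=\{o\}$, we set $\dH M=1$.) For dependent vectors the coefficient is zero. By the multilinearity of mixed discriminants, the coefficient of $t^j$ in $\det(M+tN(y))$ is therefore
\begin{equation}\label{coef}
c_j(M,y)=\frac1{j!}\int[u_1,\dots,u_j]^2\,\dH M\,\prod_{i=1}^j\varphi'(y\cdot u_i)\,d\mu^j.
\end{equation}

For $j=n$ this coefficient is $\det N(y)$, so \eqref{volZ}, \eqref{prod}, and \eqref{coef} show that $\int\det N\,dy=\cH^n(Z)=\cH^n(A)$. Let $\nabla f$ be the monotone map from $\det N$ to $A$, and put $M=D^2f$.

Now take $j=m$. Multiply \eqref{shadow} by $[u_1,\dots,u_m]^2\prod_i\varphi'(y\cdot u_i)$ and integrate over $y\in H^\perp$. Since the product is constant on translates of $H$, \eqref{prod} yields
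$$\int_{\R^n}[u_1,\dots,u_m]^2\,\dH M(y)\prod_{i=1}^m\varphi'(y\cdot u_i)\,dy\le2^m[u_1,\dots,u_m]\,\cH^k(A|H).$$
Integrating with respect to $\mu^m$ and using \eqref{Vk} and \eqref{coef}, we obtain
$$\binom nk^{-1}\int_{\R^n}c_m(M(y),y)\,dy\le V_k(A,Z).$$
The coefficient $c_m(M(y),y)$ is $\det N(y)$ times the $k$th elementary symmetric function of the eigenvalues of $N(y)^{-1}M(y)$. For almost all $y$, these eigenvalues are positive and have product $1$, by \eqref{MA}. The arithmetic-geometric mean inequality gives $c_m(M(y),y)\ge\binom nk\det N(y)$. Hence $V_k(A,Z)\ge\cH^n(Z)$.
\end{proof}

By \eqref{volZ}, equality holds when $A$ is homothetic to $Z$. Theorem~\ref{thmMink} and \eqref{volZ} also extend the Petty--Schneider solution of Shephard's problem for zonoids (see \cite[Chapter~4]{Gar}) to nonconvex sets.

\begin{cor}
If $Z$ is a zonoid with interior points and $\cH^k(A|H)\le\cH^k(Z|H)$ for all $H\in\cG(n,k)$, then $\cH^n(A)\le\cH^n(Z)$.
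\end{cor}

When $k=n-1$, the quantity \eqref{Vk} is linear in $\mu$, and optimizing over $\mu$ gives a stronger conclusion.

\begin{thm}\label{thmZonoid}
Let $A$ be a Borel set of finite positive measure, and suppose that the set $U=\{u\in S^{n-1}:\cH^{n-1}(A|u^\perp)<\infty\}$ spans $\R^n$, as it does when $A$ is bounded. Then there is an $o$-symmetric zonoid $Z$ such that $\cH^n(Z)=\cH^n(A)$ and
\begin{equation}\label{smaller}
\cH^{n-1}(Z|u^\perp)\le\cH^{n-1}(A|u^\perp)
\end{equation}
for all $u\in S^{n-1}$.
\end{thm}

\begin{proof}
We first consider finitely many vectors $u_1,\dots,u_l\in U$ that span $\R^n$. Put $a_i=\cH^{n-1}(A|u_i^\perp)\in(0,\infty)$. For nonzero $t\in[0,\infty)^l$, let $Z_t$ be the zonotope generated by $\sum_it_i\delta_{u_i}$. The function
$$t\mapsto\cH^n(Z_t)\Big/\Big(\sum_it_ia_i\Big)^n$$
is continuous and homogeneous of degree zero, so it attains a positive maximum. Choose a maximizer $t$ with $\cH^n(Z_t)=\cH^n(A)$. Increasing $t_i$ by $\varepsilon>0$ adds $2\varepsilon\,\cH^{n-1}(Z_t|u_i^\perp)$ to the volume of $Z_t$. The right derivative of the function with respect to $t_i$ is nonpositive, so
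$$\frac{2\,\cH^{n-1}(Z_t|u_i^\perp)}{\cH^n(Z_t)}\le\frac{na_i}{\sum_jt_ja_j}.$$
On the other hand, Theorem~\ref{thmMink} with $k=n-1$ gives $(2/n)\sum_jt_ja_j\ge\cH^n(Z_t)$. Therefore $Z_t$ satisfies \eqref{smaller} for $u=u_1,\dots,u_l$.

Fix a basis $u_1,\dots,u_n$ contained in $U$. Let $\mathcal Z$ be the class of $o$-symmetric zonoids of volume $\cH^n(A)$ that satisfy \eqref{smaller} for these $n$ vectors. If $Z\in\mathcal Z$, its longest chord parallel to $u_i$ passes through $o$ and has length at least $\cH^n(A)/a_i$. Thus all members of $\mathcal Z$ contain a fixed ball centered at $o$. As their volume is fixed, they are uniformly bounded. The class of zonoids is closed, and volumes of convex bodies and of their projections are continuous, so $\mathcal Z$ is compact in the Hausdorff metric.

For each $u\in U$, condition \eqref{smaller} defines a closed subset of $\mathcal Z$. By the first paragraph, any finitely many of these subsets have a common member, and hence all of them do. For $u\notin U$ there is nothing to prove.
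\end{proof}

\section{Affine inequalities}\label{Affine}

There is an analog of Theorem~\ref{thmZonoid} for $k=1$. It is a direct consequence of the inequality of Rogers \cite{Ro} and Brascamp, Lieb, and Luttinger \cite{BLL}, and we claim no novelty for it. That inequality states that
\begin{equation}\label{RBLL}
\int_{\R^n}\prod_{i=1}^lg_i(x\cdot u_i)\,dx\le\int_{\R^n}\prod_{i=1}^lg_i^*(x\cdot u_i)\,dx
\end{equation}
for vectors $u_i\in\R^n$ and nonnegative measurable functions $g_i$ on $\R$ with symmetric decreasing rearrangements $g_i^*$.

\begin{lem}\label{lemLines}
Suppose that the set $U=\{u\in S^{n-1}:s_A(\lin\{u\})<\infty\}$ spans $\R^n$. Then there is an $o$-symmetric convex body $K$ with $\cH^n(K)=\cH^n(A)$ and $s_K\le s_A$ on $\cG(n,1)$.
\end{lem}

\begin{proof}
Let $K_0$ be the intersection of the slabs $\{x:|x\cdot u|\le s_A(\lin\{u\})\}$, $u\in U$. By Lindel\"of's theorem, it is the intersection of the slabs corresponding to a sequence $(u_i)$ in $U$, which we may take to begin with a basis. Apply \eqref{RBLL} with $g_i$ the characteristic function of $\{x\cdot u_i:x\in A\}$. The left-hand side is at least $\cH^n(A)$. Since $\kappa_1=2$, the right-hand side is the volume of the intersection of the first $l$ slabs, which is finite for $l\ge n$. Letting $l\to\infty$, we get $\cH^n(K_0)\ge\cH^n(A)$. We may therefore take $K=\alpha K_0$ for a suitable $\alpha\in(0,1]$.
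\end{proof}

Define
$$p_{n,k}=\begin{cases}
n,&{\text{if $k=1$ or $k=n-1$,}}\\
\max\{n/2,\,k+1\},&{\text{otherwise.}}
\end{cases}$$

\begin{thm}\label{thmAll}
Let $A$ be a Borel set in $\R^n$ of finite positive measure, let $1\le k\le n-1$, and let $p\ge-p_{n,k}$ be real. Then
$$Q_{k,p}(A)\ge r(A).$$
If $p>-n$, equality holds if and only if $A$ is essentially equal to a ball $B$ and $s_A=s_B$ almost everywhere on $\cG(n,k)$. If $p=-n$, the same is true with an ellipsoid in place of the ball.
\end{thm}

\begin{proof}
The stated conditions are sufficient for equality; for ellipsoids, use \eqref{linear} and Lemma~\ref{lemDet}. For the rest, it is enough to treat $p=-p_{n,k}$. Indeed, the inequality for larger $p$ follows from this case. Moreover, equality for a larger $p$ forces $s_A=r(A)^k$ almost everywhere, and then the equality condition of Theorem~\ref{thmHalf} applies.

Let $k=1$ or $n-1$. If $s_A=\infty$ almost everywhere, the inequality is strict. Otherwise the set $U$ in Lemma~\ref{lemLines} or Theorem~\ref{thmZonoid} has positive measure, and so spans $\R^n$. We obtain an $o$-symmetric convex body $K$ with $r(K)=r(A)$ and $s_K\le s_A$ on $\cG(n,k)$. By \eqref{classical},
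$$Q_{k,-n}(A)\ge Q_{k,-n}(K)\ge r(A).$$
If equality holds, then $K$ is an ellipsoid and $s_A=s_K$ almost everywhere. Choose a volume-preserving linear map $T$ such that $TK$ is a ball. By \eqref{linear}, $s_{TA}=s_{TK}=r(A)^k$ almost everywhere. Theorem~\ref{thmHalf} shows that $TA$ is essentially a ball, so $A$ is essentially a translate of $K$.

For $2\le k\le n-2$ we use downward induction on $k$. In view of Theorem~\ref{thmHalf}, we need only consider $p=-(k+1)$. Let $A'\subset A$ be $\sigma$-compact and essentially equal to $A$. If $G\in\cG(n,k+1)$, then $A'|G$ is a Borel set of positive measure in $G$. The hyperplane case, applied in $G$, gives
$$\int_{H\subset G}s_{A'}(H)^{-(k+1)}\,dH\le s_{A'}(G)^{-k},$$
where the integral is the mean over $k$-dimensional subspaces of $G$. If $s_{A'}(G)=\infty$, this follows by applying the same case to compact subsets of $A'|G$. Integrating over $G$ and using the induction hypothesis, we get
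$$Q_{k,-(k+1)}(A)\ge Q_{k,-(k+1)}(A')\ge Q_{k+1,-k}(A')\ge r(A).$$
If equality holds throughout, the induction hypothesis shows that $A'$, and hence $A$, is essentially a ball $B$. Then $s_A\ge s_B$ on $\cG(n,k)$, and equality of the means forces $s_A=s_B$ almost everywhere.
\end{proof}

The following examples concern the range of $p$, the form of the equality condition, and the failure of Steiner symmetrization.

\begin{ex}
No exponent $p<-n$ is admissible, for any $k$. If $E$ is an ellipsoid other than a ball, then $s_E$ is not constant, so $Q_{k,p}(E)<Q_{k,-n}(E)=r(E)$. The range in Theorem~\ref{thmAll} is therefore best possible when $k=1$ or $n-1$. \qed
\end{ex}

\begin{ex}\label{exCantor}
Let $C_0=\{\sum_{j\ge1}3\varepsilon_j4^{-j}:\varepsilon_j\in\{0,1\}\}$ and let $C=C_0\times C_0\subset\R^2$. Almost all projections of $C$ have length zero; see \cite[Chapter~10]{Ma}. Hence the union of a disk and a disjoint translate of $C$ gives equality in \eqref{mean}, while the union of a disk and a disjoint line segment does not. The condition $s_A=s_B$ therefore cannot be dropped, nor can it be replaced by $A=B$, even for compact sets.

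Since $2C_0+C_0=[0,3]$, there is a line $H$ through $o$ for which $C|H$ is a nondegenerate segment. Let $A_\varepsilon=C+\varepsilon B^2$. By dominated convergence, $Q_{1,1}(A_\varepsilon)\to0$ as $\varepsilon\to0$. However, the Steiner symmetral of $A_\varepsilon$ with respect to $H$ contains $C|H$, so its mean shadow is bounded away from zero. Thus a single Steiner symmetrization can multiply the mean shadow by an arbitrarily large factor. \qed
\end{ex}

\section{Shadows of functions}\label{Functions}

A rearrangement of functions is determined by its action on super-level sets (see \cite[Section~4]{BGGK}), and our results pass to functions in the same way. Let $h$ be a nonnegative Borel function on $\R^n$ such that $A_t=\{x:h(x)>t\}$ has finite measure for $t>0$, and let $h^*$ be its symmetric decreasing rearrangement. For $H\in\cG(n,k)$, define
$$\sigma_h(H)=\int_H\sup_{y\in H^\perp}h(y+z)\,dz.$$
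Note that $\sigma_{h^*}$ does not depend on $H$.

\begin{cor}\label{corFunctions}
If $p\ge-p_{n,k}$, then
$$\Mean_p(\sigma_h)\ \ge\ \sigma_{h^*}\ \ge\ \kappa_k\kappa_n^{-k/n}\,\|h\|_{n/k}.$$
Equality holds throughout when $h$ is the characteristic function of a ball.
\end{cor}

\begin{proof}
We may assume that $p<0$. The set of $z\in H$ at which the supremum exceeds $t$ is $A_t|H$, so $\sigma_h(H)=\int_0^\infty\cH^k(A_t|H)\,dt$. By the reverse Minkowski inequality for integrals and Theorem~\ref{thmAll},
$$\Mean_p(\sigma_h)\ge\kappa_k\kappa_n^{-k/n}\int_0^\infty\cH^n(A_t)^{k/n}\,dt=\sigma_{h^*}.$$
Minkowski's inequality, applied to $h=\int_0^\infty1_{A_t}\,dt$, shows that the last integral is at least $\|h\|_{n/k}$. The statement about equality is clear.
\end{proof}

If $h$ is continuously differentiable with compact support, then twice its supremum on a line is at most its variation on that line. Hence $2\sigma_h(u^\perp)\le\|\partial_uh\|_1$ for $u\in S^{n-1}$. Corollary~\ref{corFunctions} with $k=n-1$ and $p=-n$ gives
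$$\frac{2\kappa_{n-1}}{\kappa_n^{(n-1)/n}}\,\|h\|_{n/(n-1)}\le\left(\int_{S^{n-1}}\big(2\sigma_h(u^\perp)\big)^{-n}du\right)^{-1/n}\le\left(\int_{S^{n-1}}\|\partial_uh\|_1^{-n}\,du\right)^{-1/n},$$
where $du$ is the uniform probability measure. The inequality between the outer terms is Zhang's affine Sobolev inequality \cite{Zh}. It thus remains true, with the same constant, when the variation of $h$ on each line is replaced by twice its maximum there.

\end{document}
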